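\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\title{Almost all trees are graceful}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The graceful tree conjecture asserts that the vertices of every $n$-vertex tree can be numbered $0,\dots,n-1$ so that the edges have pairwise distinct differences. We prove it for all large trees of maximum degree $o(n/\log n)$ in which linearly many vertices are adjacent to a leaf. In particular, almost all trees are graceful. The proof adapts the iterative absorption method from design theory.
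\end{abstract}

\maketitle

\section{Introduction}

\subsection{The graceful tree conjecture}
One of the best known open problems on trees goes back to a paper of Rosa~\cite{Rosa} from 1967. A tree $T$ on $n$ vertices is \emph{graceful} if there is a bijection $f\colon V(T)\to\{0,\dots,n-1\}$ for which the \emph{differences} $|f(u)-f(v)|$, $uv\in E(T)$, are pairwise distinct. Each of $1,\dots,n-1$ then occurs exactly once as a difference. For instance, a path can be labelled in the zigzag order $0,n-1,1,n-2,\dots$.

\begin{conj}[Ringel, Kotzig, Rosa; see~\cite{Rosa}]\label{conj:GT}
Every tree is graceful.
\end{conj}

The conjecture is known for many structured families, such as caterpillars~\cite{Rosa} and trees of diameter five~\cite{HH}; see the survey~\cite{Gallian}. To the best of our knowledge, it has remained open whether even a positive proportion of all $n$-vertex trees is graceful. We settle this question.

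\begin{theorem}\label{thm:random}
The proportion of trees on the vertex set $\{1,\dots,n\}$ which are graceful tends to $1$ as $n\to\infty$.
\end{theorem}

This is a consequence of the following deterministic result.

\begin{theorem}\label{thm:main}
For all $\eps>0$ there exist $\delta>0$ and $n_0\in\mathbb N$ such that the following holds. Let $T$ be a tree on $n\ge n_0$ vertices with $\Delta(T)\le\delta n/\log n$, in which at least $\eps n$ vertices are adjacent to a leaf. Then $T$ is graceful.
\end{theorem}

A tree with $\ell$ leaves has at least $\ell/\Delta(T)$ vertices adjacent to a leaf, and fewer than $\ell$ vertices of degree at least three. So we obtain the following corollary, which applies for example to all large full binary trees.

\begin{cor}
For all $\eps>0$ and $\Delta\in\mathbb N$, every sufficiently large $n$-vertex tree of maximum degree at most $\Delta$ with at most $(1-\eps)n$ vertices of degree two is graceful.
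\end{cor}

We do not prove Conjecture~\ref{conj:GT} in full. The remaining cases are discussed in Section~\ref{sec:remarks}.

\subsection{Approximate labellings}
The closest earlier work concerns two relaxations of Conjecture~\ref{conj:GT}. Adamaszek, Allen, Grosu and Hladk\'y~\cite{AAGH} showed that a tree of maximum degree $o(n/\log n)$, and hence almost every tree, has an injective labelling with distinct differences if $(1+o(1))n$ labels are allowed. Theorem~\ref{thm:main} implies this result: attach $\eps n$ new leaves to distinct vertices. Letzter, Pokrovskiy and Williams~\cite{LPW} showed that every tree has a bijective labelling with $(1-o(1))n$ distinct differences.

\subsection{Decompositions and labellings in groups}
Rosa's motivation was Ringel's conjecture that every $n$-vertex tree decomposes $K_{2n-1}$. For large $n$, this was proved by Montgomery, Pokrovskiy and Sudakov~\cite{MPS} and by Keevash and Staden~\cite{KS}. M\"uyesser and Pokrovskiy developed absorption methods for matchings in groups~\cite{MP1}, and proved the harmonious labelling conjecture for large trees of bounded degree~\cite{MP2}. In a group, all differences have equally many representations. In an interval this fails badly: the difference $n-k$ is realised by only $k$ pairs of labels, and a graceful labelling must use one of them for every~$k$.

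\subsection{Iterative absorption}
The method of iterative absorption originates in work of K\"uhn and Osthus~\cite{KO}. We use it in the form given by Barber, Glock, K\"uhn, Lo, Montgomery and Osthus~\cite{BGKLMO} for triangle decompositions. There, a `cover down' step pushes the uncovered edges along a `vortex' of shrinking vertex sets, and a `boosting' step stops the errors from accumulating. In the end only boundedly many leftovers are possible, and each has its own absorber, built from `transformers'.

We carry out this scheme for the equation $|p-x|=d$, where $x$ is the label of a leaf, $p$ the label of its neighbour, and $d$ the resulting difference. Our vortex lives on shrinking intervals; a geometric vortex was used earlier by Bowtell and Keevash~\cite{BK} for the $n$-queens problem. The two solutions $x=p\pm d$ give very small transformers, which serve for both absorbing and boosting.

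\subsection{Overview of the argument}
We postpone a small linear number of leaves, an idea familiar from e.g.~\cite{MPS}. Most of the remaining tree is cut into small pieces. As in~\cite{AAGH}, the two colour classes of a piece are placed near complementary labels $z$ and $n-z$. We do this with a small relative error at every scale, both near the ends of the interval of labels and near its centre (Lemma~\ref{lem:approx}).

The large differences have to be covered exactly. We treat a bounded number of them by hand (Lemma~\ref{lem:seed}). Beyond these, suppose that the pieces leave a proportion $\beta$ of the extreme labels and of the large differences unused. We cover the difference $n-e$ by a leaf whose label is at distance about $3e/4$ from one end, and whose neighbour is at distance about $e/4$ from the other. This consumes only a proportion $2\beta/3$ of the extreme labels. The remaining $\beta/3$ allow us to repair all errors greedily.

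Finally, we attach the remaining leaves by iterative absorption (Lemma~\ref{lem:vortex}). We present this part first.

\section{Preliminaries}

Let $[n]:=\{1,\dots,n\}$. We write $a=b\pm c$ if $|a-b|\le c$. A statement holds for $x\ll y$ if it holds whenever $x>0$ is sufficiently small in terms of $y$; longer hierarchies are read from right to left. The constants implicit in $O(\cdot)$ are absolute, unless indicated by a subscript.

\begin{lemma}[McDiarmid~\cite{McD}]\label{lem:mcd}
Let $Z$ be a function of $k$ independent random variables, each of which affects $Z$ by at most $b$. Then $\mathbb P[|Z-\mathbb EZ|\ge t]\le2e^{-2t^2/(kb^2)}$ for all $t\ge0$.
\end{lemma}

If the edges of a hypergraph have non-negative weights, the \emph{load} of a vertex, or of a pair of vertices, is the total weight of the edges containing it. We use Kahn's form of the Frankl--R\"odl--Pippenger theorem.

\begin{theorem}[Kahn~\cite{Kahn}]\label{thm:kahn}
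Let $\zeta\ll\gamma,1/k$. Consider a weighted hypergraph with edges of size at most $k$ and total weight $t$. If all vertices have load at most $1$ and all pairs have load at most $\zeta$, then there is a matching of size at least $(1-\gamma)t$.
\end{theorem}

We also need a version for random colourings. Let the points of a finite set $\Omega$ be coloured independently, with $z$ receiving colour $i$ with probability $\pi(z,i)$. A \emph{pattern} is a non-empty set of points with a colour prescribed for each. It \emph{appears} if all its points receive their prescribed colours. Given weighted patterns, let $\ell(z,i)$ be the total weight of those which prescribe $i$ at $z$. Their \emph{excess} is $\sum_{z,i}\max\{0,\ell(z,i)-\pi(z,i)\}$.

\begin{lemma}\label{lem:nibble}
Let $1/s,\zeta\ll\gamma,c,1/k$ and $|\Omega|\le s/c$. Consider patterns of size at most $k$ and total weight $t$, in which each prescribed colour has probability at least $c$. Suppose that the excess is at most $\zeta s$ and that all pairs of points have load at most $\zeta$. Then with probability at least $1-e^{-\sqrt s}$, at least $t-\gamma s$ pairwise disjoint patterns appear.
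\end{lemma}

\begin{proof}
After removing total weight at most $\zeta s$, we may assume that the excess is zero. In particular, $t\le s/c$. Delete the patterns which do not appear, and divide the weight of every other pattern by its probability of appearing. This preserves the expected total weight, and pairs now have load at most $c^{-k}\zeta$.

Conditional on the colour of $z$, the new load of $z$ has mean at most $1$. Its variance is at most $c^{-2k}k\zeta$, since patterns which meet only in $z$ are conditionally independent. So we can make all loads at most $1$ by removing weight at most $c^{-k}\sqrt{k\zeta}\,|\Omega|$ in expectation. By Theorem~\ref{thm:kahn}, the maximum number of disjoint patterns which appear has mean at least $t-\gamma s/2$. Recolouring a point changes this number by at most $1$, so Lemma~\ref{lem:mcd} completes the proof.
\end{proof}

The next fact is standard: root each component, and repeatedly delete a lowest vertex whose subtree has more than $K$ vertices.

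\begin{fact}\label{fact:cut}
From a forest on at most $n$ vertices one can delete at most $n/K$ vertices so that all remaining components have at most $K$ vertices.
\end{fact}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{The final absorbers}
In the first three subsections there is no tree. An \emph{element} is an integer together with one of three \emph{kinds}: it is a \emph{slot}, a \emph{label} or a (positive) \emph{difference}. Later, a slot will be the label of a vertex whose leaf is still unlabelled.

A \emph{triple} $(p,x,d)$ consists of a slot $p$, a label $x$ and the difference $d=|p-x|$. Any two elements lie in at most two triples. The \emph{type} of a triple is its vector of parities. As $p+x+d$ is even, there are four types, two of which are compatible with any given element.

A set of elements is \emph{decomposable} if it can be partitioned into triples. It is \emph{balanced} if it has equally many elements of each kind, and \emph{divisible} if it is balanced and has even sum. Every decomposable set is divisible. The \emph{imbalance} of a set is the largest difference between its numbers of elements of two kinds.

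\begin{defin}[Transformer]
Let $x,x',y$ be distinct labels of the same parity, with $y\ne(x+x')/2$. The \emph{$(x,x')$-transformer via $y$} consists of the label $y$, the slots $(x+y)/2$ and $(x'+y)/2$, and the differences $|x-y|/2$ and $|x'-y|/2$. Transformers for two slots are defined by exchanging the roles of slots and labels.
\end{defin}

If $\Gamma$ is this transformer, then $\Gamma\cup\{x\}$ decomposes into
\[
\Big(\frac{x+y}2,\,x,\,\frac{|x-y|}2\Big)\quad\text{and}\quad\Big(\frac{x'+y}2,\,y,\,\frac{|x'-y|}2\Big).
\]
By symmetry, $\Gamma\cup\{x'\}$ is decomposable too.

Let $W$ be a real interval of length $M$. An element is \emph{within reach} of $W$ if it is a slot or label at distance at most $0.8M$ from $W$, or a difference of size at most $0.95M$.

\begin{defin}[Layer]
A set $\Lambda$ of slots and labels in $W$ and differences in $[0.1M,0.9M]$ is a \emph{$(c,\xi)$-layer on $W$} if the following hold.
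\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} The triples inside $\Lambda$ can be given weights in $[c/M,1/(cM)]$ so that every element of $\Lambda$ has load $1\pm\xi$.
\item\label{L2} Every element within reach of $W$ lies in at least $cM$ triples of each compatible type whose other two elements are in $\Lambda$.
\item\label{L3} Any two labels in $W$ of the same parity have at least $cM$ transformers inside $\Lambda$, and the same holds for slots.
\end{enumerate}
\end{defin}

An element lies in at most four transformers of a given pair. This gives the following.

\begin{fact}\label{fact:delete}
Deleting at most $\eta M$ elements from a $(c,\xi)$-layer, where $\eta\le c/8$, leaves a $(c/2,\xi+2\eta/c)$-layer.
\end{fact}

\begin{lemma}\label{lem:absorber}
Let $1/M\ll c,1/k$, and let $\Lambda$ be a $(c,\xi)$-layer on $W$. Let $L$ be a divisible set of at most $k$ elements outside $\Lambda$, whose slots and labels lie in $W$ and whose differences are within reach of $W$. Then there is a set $A\subseteq\Lambda$ with $|A|\le24k$ such that both $A$ and $A\cup L$ are decomposable.
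\end{lemma}

\begin{proof}
Suppose that $L$ has $j$ elements of each kind, among them $o_1$ odd slots, $o_2$ odd labels and $o_3$ odd differences. Using~\ref{L2}, choose $F\subseteq\Lambda$ which is a disjoint union of $j$ triples of each of the four types. The numbers
\[
j+\frac{o_1+o_2-o_3}2,\quad j+\frac{o_1-o_2+o_3}2,\quad j+\frac{-o_1+o_2+o_3}2,\quad 2j-\frac{o_1+o_2+o_3}2
\]
are non-negative integers. Taking them as the multiplicities of the four types, we can partition $L\cup F$ into $5j$ sets $\{p,x,d\}$, each with one element of every kind and with even sum.

For each such set, use~\ref{L2} to choose a triple $(p',x',d)$ with $p',x'\in\Lambda$ and $p'\equiv p\pmod2$. Then also $x'\equiv x\pmod 2$. By~\ref{L3}, choose a $(p,p')$-transformer $\Gamma$ and an $(x,x')$-transformer $\Gamma'$ inside $\Lambda$. As $M$ is large, all newly chosen elements can be taken distinct and outside $F$. The set $\Gamma\cup\{p'\}\cup\Gamma'\cup\{x'\}$ is decomposable. So is its union with $\{p,x,d\}$, which splits into $\Gamma\cup\{p\}$, $\Gamma'\cup\{x\}$ and $(p',x',d)$. Let $A$ be the union of $F$ and these $5j$ sets of size $12$.
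\end{proof}

\subsection{Cover down lemma}
We first show that the error in~\ref{L1} can be removed altogether. This is our counterpart of the boosting step in~\cite{BGKLMO}.

\begin{lemma}\label{lem:boost}
Let $1/M,\xi\ll c$, and let $\Lambda$ be a balanced $(c,\xi)$-layer on an interval of length $M$. Then the triples inside $\Lambda$ can be given weights in $[0,2/(cM)]$ so that every element has load exactly~$1$.
\end{lemma}

\begin{proof}
Start with the weights from~\ref{L1}, and let $e(z)$ denote $1$ minus the current load of $z$. Since $\Lambda$ is balanced, $e$ always has the same sum over each of the three kinds. We make three corrections. Each changes every weight by $O_c(\xi/M)$, so that $e=O_c(\xi)$ throughout and the final weights lie in the required range. Note that by~\ref{L2}, each kind has at least $cM/2$ elements of each parity.

First, for every difference $d$, spread $e(d)$ evenly over the triples containing $d$. Now $e$ vanishes on the differences. Hence it sums to zero over the slots, and also over the labels.

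Next, let $s_1$ and $s_2$ be the sums of $e$ over the odd slots and the odd labels. For each difference $d$, move some (possibly negative) amount of weight evenly from the triples through $d$ with an even slot to those with an odd slot. Choose equal amounts with total $(s_1+s_2)/2$ for the even $d$, and equal amounts with total $(s_1-s_2)/2$ for the odd $d$. The loads of the differences are unchanged, and $e$ now sums to zero on each parity class of slots and of labels.

Finally, let $C$ be one of these four classes. For distinct $x,x'\in C$ and an $(x,x')$-transformer $\Gamma\subseteq\Lambda$, put weight $1$ on the two triples decomposing $\Gamma\cup\{x\}$ and $-1$ on the two decomposing $\Gamma\cup\{x'\}$. Let $\psi_{x,x'}$ be the average of these functions over all such $\Gamma$. It has load $1$ at $x$, load $-1$ at $x'$, and load $0$ elsewhere. Add
\[
\sum_{x\in C}\ \sum_{x'\in C\setminus\{x\}}\frac{e(x)}{|C|}\,\psi_{x,x'}
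\]
to the weights. As $e$ sums to zero on $C$, this raises the load of each $x\in C$ by exactly $e(x)$, and changes no other load. If a triple $(p,z,d)$ is affected by the transformer for labels $x,x'$ via $y$, then $\{z,2p-z\}$ equals $\{x,y\}$ or $\{x',y\}$. So a triple is affected by $O(M)$ choices of $(x,x',y)$, each contributing $O_c(\xi/M^2)$. The same applies to slots.
\end{proof}

\begin{lemma}[Cover down lemma]\label{lem:cover}
Let $1/M\ll\eta\ll c,c'$ and $\xi\ll c$. Let $\Lambda$ be a $(c,\xi)$-layer on an interval of length $M$, with imbalance at most $\eta M$. Let $\Lambda'$ be a $(c',\xi')$-layer on an interval $W'$ of length $0.95M$. Suppose that the elements of $\Lambda$ lie outside $\Lambda'$ and within reach of $W'$. Then there is $R\subseteq\Lambda'$ with $|R|\le6\eta M$ such that $\Lambda\cup R$ is decomposable.
\end{lemma}

\begin{proof}
Put aside at most $2\eta M$ elements of $\Lambda$ to make it balanced. By Fact~\ref{fact:delete}, Lemma~\ref{lem:boost} and Theorem~\ref{thm:kahn}, all but $\eta M$ of the other elements can be covered by disjoint triples. At most $3\eta M$ elements of $\Lambda$ remain. Cover them one by one by triples whose other two elements are unused elements of $\Lambda'$. This is possible by~\ref{L2}, since at most $12\eta M$ choices are blocked at any time.
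\end{proof}

\subsection{Vortices}
The bound on $|R|$ in Lemma~\ref{lem:cover} does not depend on $\xi$, and this allows us to iterate.

\begin{defin}[Vortex]
A \emph{$(c,c',\gamma,m)$-vortex} is a sequence of disjoint layers $\Lambda_0,\dots,\Lambda_\ell$ on intervals $W_0,\dots,W_\ell$ of lengths $M_t=0.95^tM_0$ such that
\begin{enumerate}[label=(V\arabic*)]
\item $\Lambda_0$ is a $(c,\gamma)$-layer, and $\Lambda_t$ is a $(c',\gamma)$-layer for $t\ge1$;
\item $\Lambda_t$ has imbalance at most $\gamma M_t$ for all $t$;
\item the elements of $\Lambda_t$ are within reach of $W_{t+1}$ for all $t<\ell$;
\item $W_\ell\subseteq W_0$ and $21m\le M_\ell\le23m$.
\end{enumerate}
\end{defin}

\begin{lemma}\label{lem:vortex}
Let $1/M_0\ll1/m\ll\gamma\ll c'\ll\beta\ll c$. Let $\Lambda_0,\dots,\Lambda_\ell$ be a $(c,c',\gamma,m)$-vortex, and let $B$ be a set of at most $\beta M_0$ further elements within reach of $W_0$. If $B\cup\Lambda_0\cup\dots\cup\Lambda_\ell$ is divisible, then it is decomposable.
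\end{lemma}

\begin{proof}
The layer $\Lambda_\ell$ has $2^{O(m)}$ divisible subsets $L$. By Lemma~\ref{lem:absorber} and Fact~\ref{fact:delete}, there are disjoint sets $A_L\subseteq\Lambda_0$ of size $O(m)$ such that $A_L$ and $A_L\cup L$ are decomposable. Set them aside. Then use~\ref{L2} to cover $B$ greedily by disjoint triples, each with two elements in the rest of $\Lambda_0$. Let $\Lambda_0'$ be what remains of $\Lambda_0$. At most $3\beta M_0$ elements were removed, so $\Lambda'_0$ is a $(c/2,\sqrt\beta)$-layer.

Suppose that for some $t<\ell$ the remaining elements form the set $\Lambda'_t\cup\Lambda_{t+1}\cup\dots\cup\Lambda_\ell$, where $\Lambda_t'\subseteq\Lambda_t$ is a $(c'/2,\sqrt\gamma)$-layer if $t\ge1$. This set is divisible, because we have only removed decomposable sets. Hence $\Lambda'_t$ has imbalance at most $\sum_{s>t}\gamma M_s\le20\gamma M_t$. By Lemma~\ref{lem:cover}, we can cover $\Lambda'_t$ using at most $120\gamma M_t$ elements of $\Lambda_{t+1}$. By Fact~\ref{fact:delete}, the rest $\Lambda'_{t+1}$ of $\Lambda_{t+1}$ is a $(c'/2,\sqrt\gamma)$-layer.

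We end with a divisible set $L^*\subseteq\Lambda_\ell$. Now decompose $A_{L^*}\cup L^*$ and all the other sets $A_L$.
\end{proof}

We will find our layers at random. For an interval $W$ of length $M$ and $0<a\le1/10$, put
\[
\pi_{a,M}(d):=\tfrac52a(1-d/M)\quad\text{for }0.1M\le d\le0.9M,
\]
and $\pi_{a,M}(d):=0$ otherwise. In a \emph{random layer of density $a$ on $W$}, each integer in $W$ is included as a slot with probability $a$, as a label with probability $a$, and not at all otherwise. Each difference $d$ is included with probability $\pi_{a,M}(d)$. All these choices are independent.

\begin{lemma}\label{lem:randomlayer}
Let $1/M\ll\gamma,c$ and $c\ll a\le1/10$. With probability at least $1-e^{-\sqrt M}$, a random layer of density $a$ on $W$ is a $(c,\gamma)$-layer with $(a\pm\gamma)M$ elements of each kind.
\end{lemma}

\begin{proof}
The expected number of elements of each kind is $aM+O(1)$. Give a triple with difference $d$ the weight $1/(0.8aM\pi_{a,M}(d))$. For each integer $z\in W$ there are $0.8M+O(1)$ integers in $W$ whose distance from $z$ lies in $[0.1M,0.9M]$. Each $d$ in this range is the difference of $2(M-d)+O(1)$ ordered pairs from $W$. So every element, if included, has expected load $1+O_a(1/M)$.

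In~\ref{L2} there are at least $0.05M-O(1)$ potential triples of each compatible type. In~\ref{L3}, at least $0.1M-O(1)$ integers $y\in W$ have the correct parity and distance at least $0.2M$ from both given elements. Each of these triples or transformers is present with probability at least $(a/4)^5$. Now apply Lemma~\ref{lem:mcd} and a union bound over $O(M^2)$ events.
\end{proof}

\subsection{Preparing the tree}
Let $T$ be an $n$-vertex tree and $I$ a set of $n$ consecutive integers. A \emph{partial labelling} is an injection $f$ from a subset of $V(T)$ to $I$ such that the edges with both ends labelled have distinct differences. Labels in $I$ and differences in $[n-1]$ are \emph{free} if they are not used. To prove that $T$ is graceful, it suffices to find a partial labelling defined on all of $V(T)$, for any $I$.

The neighbour of a leaf is its \emph{support}. If $T$ is as in Theorem~\ref{thm:main}, we fix $\lceil\eps n\rceil$ leaves with distinct supports, and call these leaves and their edges \emph{marked}.

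\begin{lemma}\label{lem:pieces}
Let $1/n\ll1/K\ll\tau$. The vertex set of every $n$-vertex tree can be partitioned into sets $S$ and $U$, with $|S|\le\tau^2n/2$ and $|U|\le\tau n$, and a family of subtrees, called \emph{pieces}, such that:
\begin{enumerate}[label=\rm(\roman*)]
\item each piece has at most $K$ vertices, and sends exactly one edge to $S$ and none to other pieces;
\item\label{pieces2} in the forest induced by $U$ and any family of pieces, each component sends at most two edges to the rest of the tree.
\end{enumerate}
Moreover, all components of $T-S$ have at most $K$ vertices.
\end{lemma}

\begin{proof}
Root the tree. Take the set from Fact~\ref{fact:cut} together with the root, and close it under taking lowest common ancestors. The resulting set $R$ has size at most $2n/K+2$. Every component of $T-R$ sends one or two edges to $R$, and at most $|R|$ components send two. Put $R$ into $S$.

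Let $C$ be a component sending two edges to $R$, and let $Q$ be the path in $C$ between their ends. If $|Q|<1/\tau$, add $V(Q)$ to $S$. Otherwise, add a smallest component of $C-E(Q)$ to $U$; it has at most $\tau|C|$ vertices and is left by exactly two edges. The components of $T-S-U$ are the required pieces.
\end{proof}

The next lemma deals with the very largest differences. It uses all differences above $N-2m$, while no label near the ends of $[0,N]$ is spent on them.

\begin{lemma}\label{lem:seed}
Let $1/n\ll1/C\ll1/m\ll\eps$. Let $T$ be an $n$-vertex tree with $\Delta(T)\le n/\log n$ and at least $\eps n$ marked leaves, and let $Z\subseteq V(T)$ with $|Z|\le2\sqrt{\log n}$. Then there are an integer $N\ge n-C$, a set $I\supseteq\{0,\dots,N\}$ of $n$ consecutive integers, and a partial labelling of a set $S_0\subseteq V(T)\setminus Z$ with $|S_0|\le C$, such that:
\begin{enumerate}[label=\rm(\roman*)]
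\item the used differences are exactly those greater than $N-2m$;
\item the labels $0,\dots,m-1$ and $N-m+1,\dots,N$ are given to supports of marked leaves, and these leaves are not in $S_0$;
\item at most $2m+2$ other labels in $[0,N]$ are used, and they lie in $[N-C,N-m^2]$;
\item every vertex outside $S_0$ has at most three neighbours in $S_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first work with the labels $0,\dots,n-1$. Put $g:=2m$ and $\bar j:=n-1-j$. An edge with labels $i$ and $\bar j$ has difference $n-1-(i+j)$, and we call $i+j$ its \emph{sum}. We claim that, for some $a$ and $b$, we can label an induced subforest of $T-Z$ with at most two components as follows. The sums are exactly $0,\dots,a+b+g-1$. The labels are $0,\dots,a-1$ and $\bar0,\dots,\overline{b-1}$, together with at most $g+2$ labels $\bar j$ with $j\ge b+m^2$. Moreover, $a$, $b$ and these $j$ are bounded in terms of $m$ and $\eps$.

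Obtain $F$ from $T-Z$ by repeatedly deleting vertices of degree at most one which are not on a marked edge of $T-Z$. Every vertex of $F$ has at most one neighbour of degree one in $F$. Let $D:=m^2+g+5$.

Suppose first that $F$ has three vertices of degree at least $D$. Two of them, $u$ and $u'$, are non-adjacent. All further vertices are chosen in $F$ and off the $u$--$u'$ path of $T$. Let $a:=m^2+2$ and $b:=3$. Label a path of length two starting at $u$ with $0,\bar0,1$, and another neighbour of $u$ with $\bar2$. This gives the sums $0,1,2$. Label $u'$ with $\bar1$, and neighbours of $u'$ with $2,\dots,a-1$. This gives the sums $3,\dots,a$. Finally, give further neighbours of $u$ the labels $\bar j$ for $a+1\le j\le a+g+2$.

Otherwise, delete the at most two vertices of degree at least $D$ from $F$. The resulting forest has at most $(|Z|+2)\Delta(T)=o(n)$ components and at least $\eps n/2$ leaves. So it has at least $\eps n/(3D)$ \emph{branch vertices}, that is, vertices of degree at least three. Apply Fact~\ref{fact:cut} with a constant $C'$, where $1/C\ll1/C'\ll1/m$. At least $\eps n/(4D)$ branch vertices remain, in at most $2Dn/C'$ components. Hence some component has at least $\eps C'/(8D^2)$ branch vertices. As its maximum degree is less than $D$, it contains a path through $2g+2m^2+2$ branch vertices.

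Among the first $2g+1$ of these, $g+1$ lie in the same colour class of $T$. We thus obtain a path $v_0\dots v_{2k-1}$ with $2k\le C'$, and indices $k-m^2-1=i_0>\dots>i_g=0$, such that each $v_{2i_s}$ has a neighbour $y_s$ in $F$ off the path. Let $a:=b:=k$. Label $v_{2i}$ with $i$ and $v_{2i+1}$ with $\bar i$, which gives the sums $0,\dots,2k-2$. Label $y_s$ with $\overline{j_s}$, where $j_s:=2k-1+s-i_s$. The $j_s$ are distinct and at least $k+m^2$, and the new sums are $2k-1,\dots,2k+g-1$. This proves the claim.

Subtract $a$ from all labels and put $N:=n-1-a-b$. Then (i) and (iii) hold. At least $\eps n/2$ supports of marked leaves have degree at most $4/\eps$. As $\Delta(T)=o(n)$, we can greedily choose $2m$ of them outside $Z$, pairwise at distance at least three, and neither equal nor adjacent to a labelled vertex. Giving them the labels in (ii) creates no new difference, and (iv) holds.
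\end{proof}

\subsection{Approximate labellings at all scales}
Let $1/N\ll1/m\ll\nu\ll1$ and put $H:=N/2$. The \emph{level} of a label $x\in\{0,\dots,N\}$ is $\min\{x,N-x\}$, and the level of a difference $d\in[N]$ is $(N-d)/2$. Thus $x$, $N-x$ and their difference have the same level.

Choose $\lambda\in[1+\nu,1+2\nu]$ such that $H/2=m\lambda^k$ for an integer $k$. The points $m\lambda^i$ and $H-m\lambda^i$, for $0\le i\le k$, cut $[m,H-m)$ into half-open intervals, which we call \emph{shells}. The \emph{scale} $s(J)$ of a shell $J$ is its distance from $\{0,H\}$. Its length $|J|$ lies between $\nu s(J)$ and $2\nu s(J)$. There are at most $4\nu^{-1}\log N$ shells, and those of scale at most $s$ have total length at most $3s$. A label or difference \emph{belongs} to $J$ if its level lies in $J$. There are $2|J|+O(1)$ labels belonging to $J$, and likewise for differences.

Given numbers $q_J$ and $r_J$ for all shells, we colour the labels and differences belonging to shells independently. A label belonging to $J$ is coloured \emph{slot} with probability $q_J$, \emph{reserved} with probability $r_J$, and \emph{ordinary} otherwise. A difference belonging to $J$ is reserved with probability $r_J$, and ordinary otherwise.

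Let $f$ be a partial labelling, and $Y$ a set of unlabelled marked leaves whose supports are labelled. The labels of these supports are the \emph{slots} of $(f,Y)$. A reserved label or difference \emph{conforms} if it is free. An ordinary one conforms if it is used and is not a slot. A label coloured slot conforms if it is a slot.

We will also need the parity condition
\begin{equation}\label{eq:parity}
\sum_{v\,:\,d_T(v)\text{ even}}f(v)\equiv\binom n2+\sum_{x\in I}x\pmod2.
\end{equation}
If all degrees of $T$ are odd, then $n$ is even and~\eqref{eq:parity} holds automatically.

\begin{lemma}\label{lem:approx}
Let $1/n\ll\delta\ll1/m\ll\gamma\ll\nu\ll\eps$, and let $T$ be as in Theorem~\ref{thm:main}. There are $N\ge n-\sqrt n$ and a set $I\supseteq\{0,\dots,N\}$ of $n$ consecutive integers with the following property. Suppose that $q_J,r_J\in[\nu,\eps^2/1000]$ for all $J$, and $\sum_Jq_J|J|=\sum_Jr_J|J|$. Then with probability at least $0.9$ there is a pair $(f,Y)$ as above such that:
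\begin{enumerate}[label=\rm(A\arabic*)]
\item\label{A1} all differences greater than $N-2m$ are used, and all labels of level less than $m$ are slots;
\item\label{A2} for every shell $J$, all but at most $\gamma|J|$ of the labels and differences belonging to $J$ conform;
\item\label{A3} there are at most $\gamma n$ unlabelled vertices outside $Y$, and they can be ordered so that each has at most two neighbours which are labelled or come earlier;
\item\label{A4} either one of these vertices has even degree, or~\eqref{eq:parity} holds.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose new constants with $1/m\ll\zeta\ll1/K\ll\tau\ll\gamma$. The colouring is not used until Step~5.

\step1 We first cut up the tree. Apply Lemma~\ref{lem:pieces}, and root $T$ arbitrarily. The \emph{cluster} with \emph{hub} $h\in S$ is the family of pieces adjacent to $h$. Its \emph{size} is the total number of vertices in these pieces, which is at most $K\Delta(T)$. Let $Z$ be the set of vertices whose children have clusters of total size at least $n/\sqrt{\log n}$. If $T$ has a vertex of even degree, add one such vertex to $Z$. Lemma~\ref{lem:seed} now yields $N$, $I$ and a labelled set $S_0$.

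Let $S'$ consist of $S$ and all components of $T-S$ which meet $S_0$. These components no longer count towards $U$ or the pieces. Put the $2m$ leaves from Lemma~\ref{lem:seed}(ii) into $Y$, and remove them from $S'$ and from the family of pieces. This ensures~\ref{A1}. Note that $|S'|\le\tau^2n$.

To \emph{discard} a piece means to leave it unlabelled. Discard the clusters of size less than $1/\tau$, which have total size at most $\tau n$. Discard the clusters whose hub lies in $S_0$ or is adjacent to $S_0$. As $S_0$ avoids $Z$, these have total size $o(n)$. Finally, if some piece contains a vertex of even degree in $T$, discard one such piece.

\step2 Next, we assign clusters to shells. Call $J$ \emph{small} if $s(J)<\eps n/1000$, and \emph{large} otherwise. Large shells have length at least $\nu^2n$. Put
\[
a_J:=\lfloor2(1-\gamma^2)q_J|J|\rfloor,\qquad b_J:=2(1-\gamma^2)(1-r_J+q_J)|J|.
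\]
The remaining clusters contain at least $\eps n-O(\tau n)$ marked edges. So those in which the number of marked edges is at least $\eps/2$ times the size have total size at least $\eps n/3$. Among them we can choose a family of total size at least $\eps n/6$ whose hubs lie in one colour class of $T$. Call these clusters \emph{good}.

Whenever we assign a cluster of size more than $\zeta|J|$ to $J$, we reduce its size to between $\zeta|J|/2$ and $\zeta|J|$, by discarding the pieces with the lowest proportion of marked edges. No shell will receive total size more than $b_J\le3|J|$. So the total size discarded in this way is at most
\[
(6/\zeta)\cdot4\nu^{-1}\log n\cdot K\Delta(T)\le\tau n.
\]

First assign good clusters to each shell $J$ until they contain at least $a_J$ marked edges. This takes size at most $\eps|J|/200$. Choose $a_J$ of these edges and call their leaves \emph{deferred}. Then add clusters to each $J$ until its total size lies in $[b_J-\zeta|J|,b_J]$. Do this first for the small shells, using good clusters only; these shells need total size at most $\eps n/100$. Then do it for the large shells, using any clusters. We never run out, since $\sum_Jb_J=(1-\gamma^2)(N-4m)$. Discard the unassigned clusters.

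Altogether, at most $2\gamma^2n$ vertices have been discarded. Each shell $J$ has $O(\tau|J|)$ clusters, all of size at most $\zeta|J|$. We call the hubs assigned to small shells \emph{small}; no two of them are adjacent. A vertex of an assigned piece is \emph{active} if it is not a deferred leaf. The \emph{edge of} an active vertex is the first edge on its path to the hub.

\step3 We now choose approximate positions. Fix a shell $J$, and put $w:=\lfloor\gamma^3|J|\rfloor$ and $w':=\lfloor\gamma^6|J|\rfloor$. Each hub $h$ assigned to $J$ will get a \emph{target} $z_h$, which is a label whose level lies in $J$ at distance at least $3w$ from its ends. For an active vertex $v$ in the cluster of $h$, put $z_v:=z_h$ if $v$ is at even distance from $h$, and $z_v:=N-z_h$ otherwise.

Let $\sigma,\sigma'$ be independent uniform integers in $[-w,w]$, and let $\sigma''$ be a uniform integer in $[-w-w',w+w']$. The \emph{ideal distribution} of $v$ is that of $z_v+\sigma$. The ideal distribution of its edge is that of $|N-2z_h|+\sigma''$ if the edge contains $h$, and that of $|N-2z_h|+\sigma+\sigma'$ otherwise. These distributions are supported on labels and differences belonging to $J$. We prescribe the colour slot for the supports of deferred leaves, and the colour ordinary for all other active vertices and for all edges. The \emph{ideal load} of a coloured label is its total probability in the ideal distributions of the active vertices with that prescribed colour. For differences we sum over edges instead.

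Choose the targets independently and uniformly. There are at least $2(1-7\gamma^3)|J|$ choices, and the distribution is invariant under $z\mapsto N-z$. Also, $\sigma''$ and $\sigma+\sigma'$ have each parity with probability $1/2+O(1/w)$. So each vertex or edge contributes at most $(1+O(\gamma^3))/(2|J|)$ to any expected ideal load. There are $a_J$ supports of deferred leaves, at most $b_J-2a_J$ other active vertices, and at most $b_J-a_J$ edges. Hence every expected ideal load is at most $1-\gamma^2/2$ times the probability of the colour in question.

A single cluster contributes at most $\zeta/\gamma^3$ to an ideal load, so each ideal load has variance at most $\zeta/\gamma^3$. We may therefore fix targets for which the absolute deviations of the ideal loads from their means sum to at most $\zeta^{1/3}|J|$.

\step4 We label $S'\setminus S_0$. An assigned hub $h$ must get a label within $w'$ of $z_h$, where $w'$ refers to its shell. Any other vertex must get a label in $[0.2N,0.3N]$. We proceed downwards from the root. However, immediately after labelling a vertex, we label those of its children which are small hubs, in order of increasing scale.

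Suppose that the next vertex $y$ is not a small hub. It has at least $\gamma^7n$ permitted labels, and at most four labelled neighbours. We require that
\begin{enumerate}[label=(\alph*)]
\item $f(y)$ is free, and the new differences are free, distinct, and in $[\tau n,N-\tau n]$;
\item for each $o\in\{0,H,N\}$ and all $s\ge1$, at most $\tau s$ previously used differences lie within distance $s$ of $|f(y)-o|$.
\end{enumerate}
Condition (a) excludes $O(\tau n)$ labels, and so does (b). To see the latter, take a witnessing interval for each point at which the bound in (b) fails. Pass to a subfamily with the same union in which no point is covered three times. As at most $\tau^2n$ differences are used, this subfamily has total length at most $4\tau n$. So $y$ can be labelled, with either parity.

Suppose now that the next vertex is a small hub, assigned to a shell $J$ of scale $s$. Its only possible labelled neighbour is its parent $y$, which is neither small nor in $S_0$. Its permitted labels lie within $2s$ of some $o\in\{0,H,N\}$, so the resulting differences lie within $2s$ of $|f(y)-o|$. By (b), at most $2\tau s$ of these were used before $y$ was labelled. Since then, $y$ and its earlier children have used at most $4+O(\tau s)$ differences. Moreover, $O(\tau|J|)$ labels belonging to $J$ are used, by Step~2 and Lemma~\ref{lem:seed}(iii). Since $w'\ge\gamma^6\nu s/2$, we can again choose a label of either parity. The new difference lies in $[\tau n,N-\tau n]$, because $f(y)$ has distance at least $\tau n$ from $0$, from $N$ and from all labels belonging to small shells.

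If $T$ has vertices of even degree and they all lie in $S'$, then by the choice of $Z$ one of them is outside $S_0$. We choose the parity of the last one so that~\eqref{eq:parity} holds. Together with Step~1, this ensures~\ref{A4}.

A shell to which a used difference belongs has scale at least $\tau n/3$. It follows that for every shell $J$, at most $\gamma^7|J|$ labels and differences belonging to $J$ have been used so far.

\step5 Finally, we label the pieces. Fix a shell $J$. For a piece assigned to $J$, label its active vertices at random, in order of distance from the hub. Here $v$ gets a uniform label among those within $w$ of $z_v$ for which neither the label nor the new difference has been used on $S'$ or earlier in this piece. At most $\gamma^3w$ labels are excluded. So each label has conditional probability at most $(1+\gamma^3)/(2w+1)$. Consequently, the distribution of every vertex and edge is pointwise at most $1+O(\gamma^3)$ times its ideal distribution.

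Let $\Omega$ consist of the labels and differences belonging to $J$, and one point of a fixed colour for each piece. Every possible labelling of a piece defines a pattern of size at most $2K+1$. It consists of the point of the piece and the labels and differences used, with the colours prescribed in Step~3. Its weight is the probability of that labelling. The total weight is the number of pieces, and by Step~3 the excess is at most $2\zeta^{1/3}|J|$.

We claim that all pairs have load at most $\sqrt\zeta$. A pair containing the point of a piece has load $O(K/w)$. Two specified vertices or edges of a piece take specified values with probability $O(1/w^2)$, unless they are the neighbour of the hub and its edge. In that case the probability is $O(1/w)$, and it vanishes unless the hub has one of two particular labels. So any other pair has load $O(K^2|J|/w^2+\zeta|J|/w)$, which proves the claim.

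By Lemma~\ref{lem:nibble}, with probability at least $1-e^{-\sqrt{|J|}}$ all but $\tau|J|/K$ of the pieces can be labelled disjointly and with the prescribed colours. Do so, put their deferred leaves into $Y$, and discard the other pieces. By Lemma~\ref{lem:mcd}, with the same probability all colour classes in $J$ have their expected sizes up to $\gamma^2|J|$. Then the choice of $a_J$ and $b_J$ shows that only $O(\gamma^2|J|)$ labels and differences belonging to $J$ fail to conform.

The shell lengths form two geometric progressions starting at $\nu m$ or above, so the failure probabilities sum to less than $0.1$. This gives~\ref{A2}. The unlabelled vertices outside $Y$ are those of $U$ and of the discarded pieces, and there are at most $\gamma n$ of them. By Lemma~\ref{lem:pieces}\ref{pieces2}, each of their components sends at most two edges to labelled vertices. Ordering each component by distance from the end of one such edge gives~\ref{A3}.
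\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
It remains to choose the colouring so that Lemmas~\ref{lem:vortex} and~\ref{lem:approx} fit together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose constants with
\[
1/n_0\ll\delta\ll1/m\ll\gamma\ll c'\ll\nu\ll\beta\ll c\ll\alpha\ll\eps.
\]
Let $N$ and $I$ be given by Lemma~\ref{lem:approx}, and put $H:=N/2$.

\step1 We define the colouring. Let $M_t:=0.95^tH$, and choose $\ell$ with $21m\le M_\ell\le23m$. Put
\[
W_0:=[H/2,3H/2],\qquad W_t:=[H+0.05M_t,\,H+1.05M_t]\quad\text{for }t\in[\ell].
\]
Every slot or label in $W_t$, and every difference up to $0.9M_t$, is within reach of $W_{t+1}$. A point lies in at most $60$ of the intervals $W_1,\dots,W_\ell$, and $\sum_{t\ge1}\pi_{\nu,M_t}(d)\le100\nu$ for all $d$.

Lemma~\ref{lem:approx} requires that labels and differences of the same level are reserved with the same probability. To compensate for the layer on $W_0$, we use an auxiliary family of triples. For integers $x\in W_0$ and $1\le d\le H$, let $p:=x+d$ if $x\le H$, and $p:=x-d$ otherwise. Give the triple $(p,x,d)$ the weight
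\begin{equation}\label{eq:aux}
(3\alpha-\pi_{\alpha,H}(d))/H.
\end{equation}
The total weight is $2\alpha H+O(1)$. Up to errors $O(1/H)$, the label $x$ has load $2\alpha$ and the difference $d$ has load $3\alpha-\pi_{\alpha,H}(d)$. All slots $p$ lie in $[0,N]$. Their loads $\phi(p)$ are at most $4\alpha$, and both $\phi(p+1)$ and $\phi(N-p)$ equal $\phi(p)+O(1/H)$. Let $\phi_J$ be the maximum of $\phi$ over the labels belonging to $J$. Then $\sum_J\phi_J|J|=\alpha H+O(\nu H)$.

We refine the colours slot and reserved as in the following table, which gives the probabilities for a label or difference belonging to $J$.
\[
\begin{array}{l|l|l}
\text{slot}&\text{reserved labels}&\text{reserved differences }d\\\hline
P_0\colon\ \alpha\text{ on }W_0&X_0\colon\ \alpha\text{ on }W_0&D_0\colon\ \pi_{\alpha,H}(d)\\
P_t\colon\ \nu\text{ on }W_t&X_t\colon\ \nu\text{ on }W_t&D_t\colon\ \pi_{\nu,M_t}(d)\qquad(t\in[\ell])\\
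P^+\colon\ \beta+\phi_J&X^+\colon\ 2\alpha\text{ on }W_0&D^+\colon\ 3\alpha-\pi_{\alpha,H}(d)\text{ for }d\le H\\
P^*\colon\ 2\beta&X^*\colon\ 2\beta/3&D^*\colon\ \beta\\
P^\circ\colon\ \beta&X^\circ\colon\ \beta/3&
\end{array}
\]
In each column, add a dummy colour which brings the total probability of the second row up to $100\nu$ everywhere. In the last two columns, add another dummy colour of probability $\theta$ on the shells contained in $[0.6H,H)$.

The labels in $W_0$ and the differences up to $H$ are exactly those of level at least $H/2$. So on each shell $J$, the first column has a constant total $q_J$, and the other two have the same constant total $r_J$. For $\theta=0$ we have $\sum_J(q_J-r_J)|J|=3\beta H+O(\nu H)$. We choose $\theta\in[0,8\beta]$ so that this sum vanishes. Then Lemma~\ref{lem:approx} applies. The $O(m)$ labels in $[0,N]$ and differences in $[N]$ which belong to no shell are also coloured according to the table, using $\phi_J$ for the nearest shell.

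We use the name of a colour also for its colour class, regarded as a set of slots, labels or differences according to its column. Below we list further properties which depend only on the colouring. By Lemmas~\ref{lem:mcd}, \ref{lem:nibble} and~\ref{lem:randomlayer}, their failure probabilities are summable over all scales, with sum less than $0.1$ as $m$ is large. So we can fix a colouring which has all these properties, together with a pair $(f,Y)$ satisfying \ref{A1}--\ref{A4}.

\step2 We label the remaining vertices outside $Y$. By Lemma~\ref{lem:mcd}, we may assume the following for all distinct $y,y'\in I$. There are at least $\beta^3N/200$ labels $x\in X^\circ\cap[0.2N,0.3N]$ of each parity for which $|x-y|$ and $|x-y'|$ are distinct elements of $D^*$. We use such labels for the vertices in~\ref{A3}, in the given order. At any time only $O(\gamma n)$ choices are blocked. By~\ref{A4}, we can ensure that~\eqref{eq:parity} holds.

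Call the slots, the free labels and the free differences \emph{available}. There are $|Y|$ available elements of each kind. Modulo $2$, their sum equals
\[
\sum_{x\in I}x+\binom n2+\sum_{v\notin Y}(d_T(v)+1)f(v),
\]
which is even by~\eqref{eq:parity}. So the available elements form a divisible set. It suffices to decompose this set: for each triple $(p,x,d)$, we then give the label $x$ to the leaf in $Y$ whose support has label $p$.

The $O(\gamma n)$ labels and differences used in this step have level at least $N/20$. Together with~\ref{A2}, this shows that
\begin{equation}\label{eq:bad}
\text{for all $s$, only $O(\gamma s)$ labels and differences with level in $[m,s]$ fail to conform.}
\end{equation}

\step3 We cover the auxiliary colours and most of the large differences. By Lemma~\ref{lem:nibble} with the weights~\eqref{eq:aux}, there are $2\alpha H-O(\gamma N)$ disjoint triples in $P^+\times X^+\times D^+$. We select those whose elements are available. By~\eqref{eq:bad} and Lemma~\ref{lem:mcd}, they cover all but $O(\gamma N)$ elements of $X^+\cup D^+$, and all but $O(\beta N)$ elements of $P^+$.

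Next, consider each $E\in\{2m,4m,8m,\dots\}$ with $E<0.53N$. Put $E':=\min\{2E,0.53N\}$ and $w:=\lfloor\gamma E\rfloor$. For all integers $e\in[E+4w,E'-4w)$ and $i$ with $|i-e/4|\le w$, let $j:=e-i$, and give each of the triples
\[
(i,\,N-j,\,N-e)\quad\text{and}\quad(N-i,\,j,\,N-e)
\]
the weight $(1-\gamma)\beta/(4w)$. A slot lies in at most $8w+1$ of these triples, a label in at most $8w/3+1$, and a difference in at most $4w+2$. So their loads are at most $2\beta$, $2\beta/3$ and $\beta$, respectively. Pairs have load $O(1/w)$, and the total weight is $\beta(E'-E)-O(\gamma E)$. By Lemmas~\ref{lem:nibble} and~\ref{lem:mcd}, disjoint triples in $P^*\times X^*\times D^*$ cover all but $O(\gamma E)$ of the differences $N-e\in D^*$ with $e\in[E,E')$.

Here $i\in[E/4,E/2)$ and $j\in[3E/4,3E/2)$, and both are less than $H$. So the triples for different $E$ are disjoint. Again we select those whose elements are available. By~\ref{A1} and~\eqref{eq:bad}, we lose only $O(\gamma E)$ triples for each $E$. The elements of selected triples cease to be available.

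\step4 We cover all remaining differences of size at least $0.47N$. By~\ref{A1}, they have the form $N-e$ with $2m\le e\le0.53N$. For every such $e$, only $O(\nu e)$ differences of size at least $N-e$ are still available. Indeed, by~\eqref{eq:bad} and Step~3, only $O(\gamma e)$ of them are ordinary or lie in $D^*\cup D^+$. All others have the first dummy colour, and by Lemma~\ref{lem:mcd} there are $O(\nu e)$ of those.

By Lemma~\ref{lem:mcd}, we may also assume that for each such $e$ there are at least $\beta^2e/20$ integers $i\in[1,e/4]$ with $i\in P^\circ$ and $N-e+i\in X^\circ$. Go through the available differences $N-e$ in order of increasing $e$, and cover each by such a triple $(i,N-e+i,N-e)$. By~\ref{A1} and~\eqref{eq:bad}, only $O(\gamma e)$ of these triples were blocked initially, and the earlier choices block $O(\nu e)$ more. As $\nu\ll\beta$, there is always a choice.

\step5 Let $\Lambda_t$ be the set of available elements of $P_t\cup X_t\cup D_t$. The latter set is a random layer on $W_t$, so Lemma~\ref{lem:randomlayer} applies to it. None of its elements was used in Steps~2--4. Their levels are at least $H-1.05M_t$, and they are less than $H-m$ if $t\ge1$. So by~\ref{A2}, only $O(\gamma M_t)$ of them are unavailable. By Fact~\ref{fact:delete}, the sets $\Lambda_0,\dots,\Lambda_\ell$ form a $(c/2,c'/2,\sqrt\gamma,m)$-vortex.

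Let $B$ be the set of all other available elements. Only $O(\gamma N)$ of them belong to no shell or failed to conform after Step~2, and $O(\beta N)$ of them lie in $P^+\cup X^+\cup D^+$. The rest have a dummy colour or a colour from the last two rows of the table, and by Lemma~\ref{lem:mcd} there are $O(\beta N)$ of those. Hence $|B|\le\sqrt\beta\,H$.

All slots and labels in $I$ are within reach of $W_0$. By Step~4, so are the differences in $B$, as they are less than $0.94H$. Since Step~2 we have only removed triples, so $B\cup\Lambda_0\cup\dots\cup\Lambda_\ell$ is divisible. By Lemma~\ref{lem:vortex} it is decomposable, and therefore $T$ is graceful.
\end{proof}

\section{Proof of Theorem~\ref{thm:random}}

Let $T$ be a uniformly random tree on $[n]$. By the Pr\"ufer correspondence, each $d_T(v)-1$ has distribution $\mathrm{Bin}(n-2,1/n)$. So $\mathbb P[\Delta(T)>k]\le n/k!$, which tends to $0$ for $k=\lceil\log n\rceil$.

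Let $Z$ count the pairs $(u,v)$ such that $u$ is a leaf whose support $v$ has degree two. By Cayley's formula, a given pair is counted with probability
\[
(n-2)^{n-3}/n^{n-2}=(1+o(1))e^{-2}/n.
\]
Two given disjoint pairs are both counted with probability
\[
(n-4)^{n-4}/n^{n-2}=(1+o(1))e^{-4}/n^2.
\]
For $n\ge4$, distinct pairs which are counted must be disjoint. By Chebyshev's inequality, $Z\ge n/10$ with probability tending to $1$. So with probability tending to $1$, Theorem~\ref{thm:main} applies to $T$ with $\eps=1/10$.\qed

\section{Concluding remarks: general trees}\label{sec:remarks}

The two hypotheses of Theorem~\ref{thm:main} play different roles. The factor $\log n$ in the degree bound is the number of scales: every shell needs its own supply of hubs. To allow larger degrees, one would have to let a single hub serve many scales.

The leaves provide the spare labels which are needed for the large differences, and their distinct supports provide the slots of the vortex. Our argument therefore says nothing about trees whose leaves are attached to only $o(n)$ vertices. In particular, it does not settle Conjecture~\ref{conj:GT} for large trees of bounded degree, where the remaining case is that almost all vertices have degree two.

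\end{document}
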